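# The sharp exponent in the one-dimensional area law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quantum spin chains with fixed local dimension, bounded nearest-neighbour interactions and spectral gap $\Delta$. The area law of Arad, Kitaev, Landau and Vazirani bounds the entanglement entropy of the ground state by $\Delta^{-1}$, up to logarithms. Our first result shows that the exponent $1$ is optimal: there are chains of length $L$ with entropy at least $L/2$ and gap at least $c/(L\log^2L)$. Our second result, from which the first follows, shows that finitely many non-commuting global constraints can be enforced by local interactions with a gap of this order. Each constraint is coupled to a lattice path whose altitude is left free.

## 1. Introduction

### 1.1. Gapped spin chains

A *chain* of length $L$ and local dimension $d$ is an operator
$$H=\sum_{j=1}^{L-1}H_{j,j+1}\quad\text{on }(\mathbb C^d)^{\otimes L},$$
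where $H_{j,j+1}$ is self-adjoint, acts on sites $j,j+1$, and has norm at most $1$. We list the eigenvalues with multiplicity as $E_0\le E_1\le\cdots$ and call $E_1-E_0$ the *gap*.

If the gap is positive, the ground state is unique. Its *entropy* at a cut is $-\operatorname{tr}\varrho\log\varrho$, where $\varrho$ is its reduced density matrix on the sites to the left of the cut. Let $\mathsf S_d(\Delta)$ be the supremum of this entropy over all cuts of all chains with local dimension $d$ and gap at least $\Delta$.

Hastings (2007) proved that $\mathsf S_d(\Delta)$ is finite. Arad, Kitaev, Landau and Vazirani (2013) improved his bound to
$$\mathsf S_d(\Delta)\le C_d\,\Delta^{-1}\log^{C}(1/\Delta),\qquad \Delta\le 1/2;\tag{1.1}$$
see also Huang (2014). The problem of finding the true growth of $\mathsf S_d$ goes back to Gottesman and Hastings (2010) and Irani (2010). We solve it up to logarithmic factors.

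### 1.2. First result: the exponent is one

**Theorem 1.1.** *There are $d\in\mathbb N$ and $c,c'>0$ with the following property. For every sufficiently large power of two $L$, there is a chain of length $L$ and local dimension $d$ with*
$$\text{gap}\ \ge\ \frac{c}{L\log^2L},\qquad \text{entropy at the middle cut}\ \ge\ \frac L2 .$$
*Consequently $\mathsf S_d(\Delta)\ge c'\Delta^{-1}\log^{-2}(1/\Delta)$ for all small $\Delta$, and*
$$\lim_{\Delta\to0}\frac{\log \mathsf S_d(\Delta)}{\log(1/\Delta)}=1 .$$

**Remark 1.2.** Gottesman and Hastings (2010) obtained the exponent $1/4$. The coloured Motzkin chain of Movassagh and Shor (2016) has entropy of order $\sqrt L$ and gap $O(L^{-2})$, so it does no better. A recent preprint of Anshu, Balasubramanian, Haferkamp, Harrow and Tan reaches the exponent $1/2$ with frustration-free chains. We quote that preprint from memory, and no proof below depends on it. To our knowledge, no exponent above $1/2$ was known.

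**Remark 1.3.** Our chains are neither frustration-free nor translation invariant, and the constant $d$ is very large. We do not determine the power of the logarithm in $\mathsf S_d$.

### 1.3. Second result: enforcing non-commuting global constraints

Consider a ring $\mathbb Z_n$ with a finite-dimensional *data space* $\mathcal D_j$ at each site, and put $\mathcal D=\bigotimes_j\mathcal D_j$. A *layer* is a product $W=\prod_{j\in\mathbb Z_n}w_j$ of commuting unitary involutions, where $w_j$ acts on $\mathcal D_j\otimes\mathcal D_{j+1}$. Different layers need not commute.

**Theorem 1.4.** *Fix $k\ge2$, $\gamma\in(0,1]$ and $\delta\in(0,1/2]$. There are $K,n_0\in\mathbb N$ and $c>0$ such that the following holds for every power of two $n\ge n_0$. Suppose that layers $W_1,\dots,W_k$ fix a unit vector $\Phi\in\mathcal D$ and satisfy*
$$\sum_{a=1}^k\frac{1-W_a}{2}\ \ge\ \gamma\,(1-|\Phi\rangle\langle\Phi|).\tag{1.2}$$
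*Add to each site an auxiliary space of dimension $(2K^2)^k$. Then there is a Hamiltonian $H=\sum_{j\in\mathbb Z_n}H_j$, with $H_j$ acting on sites $j-1,j,j+1$ and $\|H_j\|\le5k$, whose gap is at least $c/(n\log^2n)$. Its ground state $\Psi$ satisfies*
$$|\langle\Psi,\Xi\otimes\Phi\rangle|^2\ge1-\delta$$
*for some unit vector $\Xi$ of the auxiliary spaces.*

**Remark 1.5.** The method resembles the treatment of Motzkin paths with free end points by Bryc and Wang (2023). They diagonalize the bulk operator in the variable dual to the altitude and replace it by the rank-one contribution of the spectral edge. What remains is a Doob transform by the edge eigenvector.

Analogous steps appear for the operator that flips corners of a path, in Proposition 2.2, Lemma 3.2 and Lemma 3.3 respectively. The essential point is that a twist $\theta$ in the dual variable moves the spectral edge by order $\theta^2/n$. For the usual one-particle Feynman–Kitaev clock the corresponding order is $\theta^2/n^2$.

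**Remark 1.6.** Several other ingredients are known. Clocks made of hopping particles or lattice paths appear in Nagaj and Wocjan (2008) and Breuckmann and Terhal (2014). The $1/n$ response of a Fermi sea to a twist is classical (Kohn, 1964). Testing a maximally entangled state with a quantum expander is due to Aharonov et al. (2014). The use of depth-one expanders for the present problem comes from the preprint mentioned in Remark 1.2.

The new step is to run several Fermi-sea clocks with non-commuting gates on the same data. They interfere only near a set of codimension two in the space of altitudes, and avoiding that set costs little energy.

### 1.4. A question from the physics literature: Gibbs states

Kuwahara, Alhambra and Anshu (2021) bounded the mutual information across a cut in the Gibbs state $e^{-\beta H}/\operatorname{tr}e^{-\beta H}$ by $\beta^{2/3}$, up to logarithms. They noted that the optimal exponent is at least $1/5$. Theorem 1.1 shows that it is at least $1/2$.

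**Corollary 1.7.** *There is $c''>0$ such that, for all large $\beta$, some chain of local dimension $d$ has a Gibbs state with mutual information at least $c''\sqrt\beta/\log\beta$ between its two halves.*

*Proof.* Take the chain of Theorem 1.1, with $L$ the largest power of two such that $(1+\log d)L^2\log^2L\le c\beta$. The excited states have total Gibbs weight $p\le d^Le^{-L(1+\log d)}=e^{-L}$. By concavity, each half has entropy at least $(1-p)L/2$. The whole state has entropy at most $\log2+pL\log d$. So the mutual information is at least $L/2$ for large $L$. ∎

Section 2 contains the spectral analysis of paths. Theorem 1.4 is proved in Section 3 and Theorem 1.1 in Section 4.

## 2. Paths with free altitude

Let $K\ge4$ and $n$ be powers of two, and let $m$ be the power of two in $[20\log n,40\log n)$. Put
$$M=Km,\qquad \Lambda=\frac2{\sin(\pi/n)},\qquad \varepsilon=\frac1{2nM^2}.$$
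We take $n$ so large that $n\ge2M$; then $2M$ divides $n$. Note that $2n/\pi\le\Lambda\le n$.

View $\eta\in\{0,1\}^{\mathbb Z_n}$ as a configuration of particles. For real $\theta$ define
$$(B_\theta g)(\eta)=e^{i\theta/n}\sum_{\eta'}g(\eta')+e^{-i\theta/n}\sum_{\eta''}g(\eta'').$$
Here $\eta'$ runs over configurations obtained by moving one particle one step to the right onto an empty site, and $\eta''$ over those obtained by such a move to the left.

We recall the free-fermion diagonalization (Lieb, Schultz and Mattis, 1961). For $N$ particles at $1\le j_1<\dots<j_N\le n$, an orthogonal eigenbasis is
$$\det\big[e^{i\xi j_b}\big]_{\xi\in\mathcal X,\ b\le N},\qquad\text{with eigenvalue }\sum_{\xi\in\mathcal X}2\cos(\xi+\theta/n).\tag{2.1}$$
Here $\mathcal X$ runs over the $N$-element sets of solutions $\xi\in(-\pi,\pi]$ of $e^{in\xi}=(-1)^{N-1}$. Indeed, blocked moves contribute vanishing determinants, and the condition on $\xi$ cancels the sign caused by a move between sites $n$ and $1$.

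**Lemma 2.1.** *For $N=n/2$ and $|\theta|\le\pi$, the largest eigenvalue of $B_\theta$ is $\Lambda\cos(\theta/n)$. On the space of all configurations, $\Lambda$ is a simple eigenvalue of $B_0$, and all other eigenvalues are at most $\Lambda-1/n$.*

*Proof.* For even $N$, the numbers $\xi$ are odd multiples of $\pi/n$. Let $\mathcal X_0$ consist of the $n/2$ such numbers with $|\xi|<\pi/2$. For $|\theta|\le\pi$, the number $\cos(\xi+\theta/n)$ is non-negative on $\mathcal X_0$ and non-positive off it. So $\mathcal X_0$ maximizes (2.1), and the sum equals $\Lambda\cos(\theta/n)$. At $\theta=0$, any other set loses at least $2\sin(\pi/n)\ge1/n$.

For odd $N$ and $\theta=0$, the sum is at most $2\cot(\pi/n)=\Lambda-2\tan(\pi/2n)\le\Lambda-1/n$. ∎

Since $B_0$ has non-negative entries, its top unit eigenvector $g_0$ can be taken non-negative.

A *path* is an $n$-periodic function $h:\mathbb Z\to\mathbb Z$ with $h_j-h_{j-1}=\pm1$ and $h_0$ even. Set $\eta_j(h)=1$ if $h_j<h_{j-1}$, and $\eta_j(h)=0$ otherwise. Write $\bar h=n^{-1}\sum_{j=1}^nh_j$.

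A *flip at $j$*, written $h\to h'$, raises a local minimum $h_j$, and its periodic copies, by $2$. It moves a particle from $j$ to $j+1$ and increases $\bar h$ by $2/n$. Let $A$ be the adjacency operator of flips and their inverses, and let $(T\phi)(h)=\phi(h+2)$.

Let $\mathcal P$ be the finite set of paths modulo $h\sim h+2M$. Let $\mathcal H_\pm$ be the space of functions on paths with $T^M\phi=\pm\phi$, with norm $\|\phi\|^2=\sum_{\mathcal P}|\phi|^2$. The unit vector
$$\Omega(h)=M^{-1/2}g_0(\eta(h))$$
belongs to $\mathcal H_+$ and satisfies $A\Omega=\Lambda\Omega$.

**Proposition 2.2.**

1. *On $\mathcal H_+$ we have $\Lambda-A\ge\varepsilon(1-|\Omega\rangle\langle\Omega|)$.*
2. *On $\mathcal H_-$ we have $\Lambda-A\ge\varepsilon$.*
3. *If $\phi\in\mathcal H_+$ vanishes somewhere on every orbit of $h\mapsto h+2$, then $\langle\phi,(\Lambda-A)\phi\rangle\ge\varepsilon\|\phi\|^2$.*

*Proof.* The eigenvalues of $T$ on $\mathcal H_\pm$ are $e^{i\theta}$, with $\theta\in(-\pi,\pi]$ and $e^{iM\theta}=\pm1$. The corresponding eigenspace consists of the functions $e^{i\theta\bar h/2}g(\eta(h))$, and $A$ acts on $g$ as $B_\theta$. By Lemma 2.1, on this eigenspace
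$$\Lambda-A\ \ge\ \Lambda\big(1-\cos(\theta/n)\big)\ \ge\ \frac{4\theta^2}{\pi^3n}\ \ge\ \frac{\theta^2}{8n}.\tag{2.2}$$
Every non-zero $\theta$ has $|\theta|\ge\pi/M$, so the right side is then at least $\varepsilon$. The value $\theta=0$ occurs only in $\mathcal H_+$, and there the second part of Lemma 2.1 applies. This proves (1) and (2).

Since $|1-e^{i\theta}|\le|\theta|$, inequality (2.2) also gives
$$\langle\phi,(\Lambda-A)\phi\rangle\ge\frac{\|\phi-T\phi\|^2}{8n}.$$
Each orbit is a cycle of length $M$. With a Dirichlet condition at one vertex, the lowest eigenvalue of its Laplacian is $4\sin^2(\pi/2M)\ge4/M^2$. This proves (3). ∎

Give $\mathcal P$ the probability law $\mathbb P(h)=\Omega(h)^2$. Call a path *flat* if $\max h-\min h<m$.

**Lemma 2.3.** $\mathbb P(h\text{ is not flat})\le2n^{-7}$.

*Proof.* By (2.1), $\eta(h)$ is a determinantal process with projection kernel $\mathcal K(j,j')=n^{-1}\sum_{\xi\in\mathcal X_0}e^{i\xi(j-j')}$. The kernel equals $1/2$ on the diagonal. At cyclic distance $s\ge1$, its modulus is at most $1/(n\sin(\pi s/n))\le1/(2s)$.

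The number $N_I$ of particles in an arc $I$ is distributed as a sum of independent Bernoulli variables, whose parameters are the eigenvalues of $\mathcal K$ restricted to $I$ (Hough et al., 2006). Hence
$$\operatorname{Var}N_I=\sum_{j\in I,\ j'\notin I}|\mathcal K(j,j')|^2\le\sum_{s=1}^{n/2}\frac{2s}{4s^2}\le\log n .$$
From $e^x\le1+x+x^2$ for $|x|\le1$ we get $\mathbb E\,e^{\pm(N_I-|I|/2)}\le n$.

The increment of $h$ over $I$ is $|I|-2N_I$. Its modulus is therefore at least $m$ with probability at most $2ne^{-m/2}\le2n^{-9}$. There are at most $n^2$ arcs. ∎

## 3. Proof of Theorem 1.4

Since $M$ grows with $n$, a site of fixed dimension cannot store $h_j$. We store only a coarse version of it.

A *word* assigns to each $j\in\mathbb Z_n$ a letter $(\eta_j,x_j,y_j)\in\{0,1\}\times\mathbb Z_K^2$. Words form an orthonormal basis of the *clock space*. The *code* of $h\in\mathcal P$ is the word
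$$\eta_j=\eta_j(h),\qquad x_j=\Big\lfloor\frac{h_j-j}{2m}\Big\rfloor\bmod K,\qquad y_j=\Big\lfloor\frac{h_j+j}{2m}\Big\rfloor\bmod K .$$
It is well defined because $2M$ divides $n$. Every code obeys the following rules at every $j$, with arithmetic in $\mathbb Z_K$.

- **(R1)** The difference $(x_j,y_j)-(x_{j-1},y_{j-1})$ lies in $\{(0,0),(-1,0)\}$ if $\eta_j=1$, and in $\{(0,0),(0,1)\}$ if $\eta_j=0$.
- **(R2)** $y_j-x_j\in\{\lfloor j/m\rfloor,\lceil j/m\rceil\}$.

A word is *well formed* if it obeys all these rules.

A *move at $j$* changes $(\eta_j,\eta_{j+1})$ from $(1,0)$ to $(0,1)$ and replaces $(x_j,y_j)$ by $(x_{j-1},y_{j+1})$. It is allowed only if (R1) at $j$ and $j+1$, and (R2) at $j$, hold both before and after the change. No other rule involves the changed entries, so moves preserve the set of violated rules.

The move at $j$ is injective, since (R1) forces the old value of $(x_j,y_j)$ to be $(x_{j+1},y_{j-1})$. On codes, the allowed moves are exactly the flips.

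Not every well-formed word is a code. To describe the others, define the *blocks* $I_b=\{bm,\dots,(b+1)m\}$ for $0\le b<n/m$.

**Lemma 3.1.** *Let $\omega=(\eta,x,y)$ be well formed, with $n/2$ particles. For each $b$ there is a unique $h^{(b)}\in\mathcal P$ with $\eta(h^{(b)})=\eta$ whose code agrees with $\omega$ on $I_b$. An allowed move at $j$ flips every $h^{(b)}$ at $j$.*

*Proof.* Along $I_b$, the quantity $y_j-x_j$ goes from $b$ to $b+1$, takes no other values, and has increments $0$ or $1$. Since $K\ge4$, the pair $(x_j,y_j)$ changes exactly once. Given $\eta$, the restriction of $\omega$ to $I_b$ is thus determined by $x_{bm}$ and the location of the change. This leaves at most $Km=M$ possibilities.

There are $M$ elements of $\mathcal P$ with steps $\eta$, and their codes have distinct restrictions to $I_b$. Indeed, a change between $j-1$ and $j$ means that $2m$ divides $h_j-j+2$ if $\eta_j=1$, and $h_j+j$ if $\eta_j=0$. This determines $h$ modulo $2m$, and $x_{bm}$ then determines it modulo $2M$. Existence and uniqueness follow.

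For the last claim, we check that the code of the flipped $h^{(b)}$ agrees with the new word on $I_b$. This is immediate if $j$ is outside $I_b$ or in its interior. If $j$ is the right end of $I_b$, both have the new value $x_j=x_{j-1}$, and (R2) determines $y_j$. If $j$ is the left end, both have the new value $y_j=y_{j+1}$, and (R2) determines $x_j$. ∎

We now couple a clock to a layer $W=\prod w_j$. Say that a move at $j$ *fires* if it changes $x_j$ and the new value is $-\lfloor j/2m\rfloor$. Define $S_j$ on the tensor product of the clock space with $\mathcal D$ as follows. If the move at $j$ is allowed and takes $\omega$ to $\omega'$, put
$$S_j(|\omega\rangle\otimes v)=|\omega'\rangle\otimes uv,\qquad u=\begin{cases}w_j&\text{if the move fires,}\\1&\text{otherwise.}\end{cases}$$
If the move is not allowed, put $S_j(|\omega\rangle\otimes v)=0$. Then $\|S_j\|\le1$.

Let the diagonal operator $R_j$ count how many of (R1), (R2) fail at $j$, and set
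$$H_W=\sum_{j\in\mathbb Z_n}\Big(\frac\Lambda n-S_j-S_j^*+R_j\Big).$$
The $j$-th term acts on sites $j-1,j,j+1$ and has norm at most $5$.

From now on we identify elements of $\mathcal P$ with their codes. A flip at $j$ fires exactly when the new altitude is congruent modulo $2M$ to
$$r_j:=j-2m\lfloor j/2m\rfloor\in[0,2m).$$
For a path $h$, put
$$U(h)=\prod_{j=1}^n w_j^{\lfloor(h_j-r_j)/2M\rfloor}.$$
The gate $u$ applied by a flip $h\to h'$ then satisfies the first of the identities
$$u=U(h')U(h)^{-1},\qquad U(h+2M)=W\,U(h).\tag{3.1}$$
By the second, $Vv=\sum_{h\in\mathcal P}\Omega(h)|h\rangle\otimes U(h)v$ is a well-defined isometry on $\{v:Wv=v\}$. Let $Q_W$ be the projection onto its range.

**Lemma 3.2.** $H_W\ge\varepsilon(1-Q_W)$.

*Proof.* We split the words into four classes, each invariant under moves and their inverses. For $\psi=\sum_\eta|\eta\rangle\otimes\psi_\eta$, put $g(\eta)=\|\psi_\eta\|$. Since $\|S_j\|\le1$,
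$$\Big\langle\psi,\sum_j(S_j+S_j^*)\psi\Big\rangle\le\langle g,B_0g\rangle.\tag{3.2}$$

*Words that are not well formed.* Here $\sum_jR_j\ge1$, so (3.2) and Lemma 2.1 give $H_W\ge1$.

*Well-formed words with $N\ne n/2$ particles.* Here (3.2) and Lemma 2.1 give $H_W\ge1/n$.

*Well-formed words with $n/2$ particles that are not codes.* Write $h^{(b)}=h^{(0)}+2o_b$ with $o_b\in\mathbb Z_M$. By Lemma 3.1, moves preserve the offsets $o_b$, so we may fix them. The map $\omega\mapsto h^{(0)}$ is then injective and takes moves to flips.

Since $\omega$ is not a code, $o_{b-1}\ne o_b$ for some $b$. Put $J=(h^{(0)}_{bm}-bm)/2\in\mathbb Z_M$. The blocks $I_{b-1}$ and $I_b$ share the letter at $bm$, so
$$\lfloor(J+o_{b-1})/m\rfloor\equiv\lfloor(J+o_b)/m\rfloor\pmod K .$$
The function $J\mapsto\lfloor J/m\rfloor\bmod K$ has no non-zero period in $\mathbb Z_M$. Some value of $J$ is therefore excluded, and the image of $\omega\mapsto h^{(0)}$ misses a point of every orbit of $h\mapsto h+2$.

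For $\psi=\sum_\omega|\omega\rangle\otimes\psi_\omega$, put $\phi(h^{(0)})=\|\psi_\omega\|$ on this image and $\phi=0$ elsewhere. By Proposition 2.2(3),
$$\langle\psi,H_W\psi\rangle\ge\langle\phi,(\Lambda-A)\phi\rangle\ge\varepsilon\|\psi\|^2 .$$

*Codes.* Every $w_j$ commutes with $W$, so we may assume that $\psi:\mathcal P\to\mathcal D$ takes values in the eigenspace $W=\pm1$. By (3.1), the components of $\phi(h)=U(h)^{-1}\psi(h)$ lie in $\mathcal H_\pm$, and $H_W$ acts on $\phi$ as $\Lambda-A$. Parts (1) and (2) of Proposition 2.2 finish the proof. ∎

Now give each of $W_1,\dots,W_k$ its own clock, and define
$$H=\sum_{a=1}^kH_{W_a}.$$
This operator has the locality and norm bounds required in Theorem 1.4. Its summands do not commute and have norm of order $n$. We show that they can nevertheless all be made much smaller than $\varepsilon$ in one state.

Call $h\in\mathcal P$ *idle* if it has a representative with all altitudes in $[2m,2M)$. For that representative $U(h)=1$, and a flip between idle paths does not fire. Let $z(h)$ be the distance from $\bar h/2M$ to $\mathbb Z$. Then
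$$h\text{ flat and }z(h)\ge2/K\quad\Longrightarrow\quad h\text{ idle}.\tag{3.3}$$

On each orbit of $h\mapsto h+2$, the values $\bar h/2M$ are $M$ equally spaced points modulo $1$. So, for $t\ge1/M$,
$$\text{the fraction of an orbit on which }z\le t\text{ is at most }2t+1/M\le3t.\tag{3.4}$$
Together with Lemma 2.3, this gives
$$\mathbb P(h\text{ is not idle})\le6/K+2n^{-7}\le8/K.\tag{3.5}$$

**Lemma 3.3.** *If $K\ge40k^2$, the lowest eigenvalue of $H$ satisfies $E_0\le360k^3\varepsilon/\log K$.*

*Proof.* For $\mathbf h=(h^1,\dots,h^k)\in\mathcal P^k$, put $\Xi(\mathbf h)=\prod_a\Omega(h^a)$. An *edge* $\mathbf h\to\mathbf h'$ is a flip of one of the $k$ paths. Give it the weight $\Xi(\mathbf h)\Xi(\mathbf h')$.

Since $A\Omega=\Lambda\Omega$, the edges incident to $\mathbf h$ have total weight $k\Lambda\,\Xi(\mathbf h)^2$. All edges together have weight $k\Lambda/2$. For $\psi=\sum_{\mathbf h}\Xi(\mathbf h)|\mathbf h\rangle\otimes G(\mathbf h)$, expanding the square gives the Doob transform identity
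$$\langle\psi,H\psi\rangle=\sum_{\mathbf h\to\mathbf h'}\Xi(\mathbf h)\Xi(\mathbf h')\,\|G(\mathbf h')-uG(\mathbf h)\|^2,\tag{3.6}$$
where $u$ is the gate applied along the edge.

*The trial state.* Let $\rho(\mathbf h)$ be the second smallest of $z(h^1),\dots,z(h^k)$. We use the classical logarithmic cutoff $\chi=f(\rho)$, where
$$f(s)=\begin{cases}0,&s\le2/K,\\[2pt] \dfrac{2\log(Ks/2)}{\log K},&2/K\le s\le2/\sqrt K,\\[6pt] 1,&s\ge2/\sqrt K.\end{cases}$$
If $h^a$ is the only path that is not idle, put $v(\mathbf h)=U_a(h^a)\Phi$, where $U_a$ is the operator $U$ for the layer $W_a$. This is well defined because $W_a\Phi=\Phi$. In all other cases put $v(\mathbf h)=\Phi$. Take $G=\chi v$.

*Edges involving a path that is not flat.* By Lemma 2.3, the edges with such a path at either end have total weight at most $k\Lambda\cdot2kn^{-7}$. They contribute at most $8k^2n^{-6}$ to (3.6).

*The remaining edges.* We claim that on these edges
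$$\|G(\mathbf h')-uG(\mathbf h)\|=|\chi(\mathbf h')-\chi(\mathbf h)|.\tag{3.7}$$
This is clear if $\chi$ vanishes at one end. Otherwise, by (3.3), each end has at most one path that is not idle. Suppose the edge flips path $a$.

- If all other paths are idle, then $v$ is given by $U_a(\cdot)\Phi$ at both ends, and (3.1) gives $v(\mathbf h')=uv(\mathbf h)$.
- If another path is not idle, then path $a$ is idle at both ends. So $u=1$ and $v(\mathbf h')=v(\mathbf h)$.

This proves (3.7).

Along an edge, $\rho$ changes by at most $1/(nM)\le1/(2K)$. Since $|f'(s)|\le2/(s\log K)$,
$$|\chi(\mathbf h')-\chi(\mathbf h)|\le\frac{4}{nM\log K}\cdot\frac{\mathbf 1\{\rho(\mathbf h)\ge1/K\}}{\rho(\mathbf h)} .$$

Let $\nu$ be any probability law on $\mathcal P^k$ that is invariant under shifting each path separately by $2$. By (3.4),
$$\nu(\rho\le t)\le\binom k2(3t)^2\le5k^2t^2,\qquad t\ge1/M.\tag{3.8}$$
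Therefore
$$\int_{\{\rho\ge1/K\}}\rho^{-2}\,d\nu\le\int_{1/K}^\infty2t^{-3}\,\nu(\rho\le t)\,dt\le10k^2\log K+1\le11k^2\log K .$$
We apply this to the law of the starting point of an edge chosen in proportion to its weight. The result is
$$\langle\psi,H\psi\rangle\le\frac{kn}2\cdot\frac{16\cdot11k^2}{n^2M^2\log K}+8k^2n^{-6}\le\frac{180k^3}{\log K}\,\varepsilon,$$
where the last step uses $\varepsilon\ge2n^{-3}$ and $n\ge K$.

Finally, (3.8) for $\nu=\Xi^2$ gives $\|\psi\|^2\ge1-20k^2/K\ge1/2$. The variational principle completes the proof. ∎

*Proof of Theorem 1.4.* Choose a power of two $K$ with
$$\frac{360k^3}{\log K}+\frac{12k}{\sqrt K}\le\gamma\delta .\tag{3.9}$$
In particular, $K\ge40k^2$.

Let $\Pi_a$ be the projection of clock $a$ onto $\Omega$, and put $Q_a^0=\Pi_a\otimes(1+W_a)/2$. By (3.5), the isometries $v\mapsto Vv$ and $v\mapsto\Omega\otimes v$ on $\{W_av=v\}$ differ in norm by at most $2\sqrt{8/K}$. Hence
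$$\|Q_{W_a}-Q_a^0\|\le4\sqrt{8/K}\le12/\sqrt K.$$

The projections $\Pi_a$ commute with each other and with every $Q_b^0$. On a joint eigenspace where some $\Pi_a$ vanishes, $\sum_a(1-Q_a^0)\ge1$. On the remaining one, $\Xi\otimes\mathcal D$, this sum is the left side of (1.2). With $\Psi^0=\Xi\otimes\Phi$, Lemma 3.2 therefore gives
$$H\ \ge\ \varepsilon\Big(\gamma\big(1-|\Psi^0\rangle\langle\Psi^0|\big)-\frac{12k}{\sqrt K}\Big).\tag{3.10}$$

By the min-max principle, $E_1\ge\varepsilon(\gamma-12k/\sqrt K)$. Lemma 3.3 and (3.9) now yield
$$E_1-E_0\ge\gamma(1-\delta)\varepsilon\ge\frac{\gamma}{4nK^2(40\log n)^2}.$$
Taking the expectation of (3.10) in the ground state, and using Lemma 3.3 and (3.9) again, gives $1-|\langle\Psi,\Psi^0\rangle|^2\le\delta$. ∎

## 4. Proof of Theorem 1.1

Let $n=4L$. Let $X=(\mathbb F_2[t]/(t^L))^2$, identified with $\mathbb F_2^{2L}$ through the coefficients. Define linear involutions of $X$ by
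$$g_1(p,q)=(p+tq,q),\qquad g_2(p,q)=(p,q+tp),$$
$$g_3(p,q)=(p+q,q),\qquad g_4(p,q)=(p,q+p).$$

The data space is $\mathcal D=\ell^2(X)\otimes\ell^2(X)$. For $1\le j\le L$, ring site $j$ holds the two qubits of the first register that record the coefficients of $t^{j-1}$. Site $L+j$ holds the same qubits of the second register. The other sites hold no data.

We use eight layers.

- For $a\le4$, let $W_a|s\rangle|s'\rangle=|g_as\rangle|g_as'\rangle$. This is a product of controlled-NOT gates on disjoint pairs of qubits at equal or adjacent sites.
- Let $W_5,W_6$ apply the Pauli operator $\sigma^z$, in both registers, to the coefficient of $t^{L-1}$ in $p$ and in $q$ respectively.
- Let $W_7,W_8$ apply $\sigma^x$ in the same way to the two constant coefficients.

**Lemma 4.1.** *These layers fix $\Phi=2^{-L}\sum_{s\in X}|s\rangle|s\rangle$ and satisfy (1.2) with $\gamma=1/1352$.*

*Proof.* Use the orthonormal Bell basis
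$$e_{u,v}=2^{-L}\sum_{s\in X}(-1)^{v\cdot s}|s+u\rangle|s\rangle,\qquad u,v\in X,$$
in which $\Phi=e_{0,0}$. For $a\le4$ we have $W_ae_{u,v}=e_{g_au,\,g_a^{\mathsf T}v}$. The layers $W_5,W_6$ multiply $e_{u,v}$ by the signs given by the two coefficients of $t^{L-1}$ in $u$. The layers $W_7,W_8$ do the same with the two constant coefficients of $v$. In particular, all eight fix $\Phi$.

Let $\psi=\sum\psi_{u,v}e_{u,v}$, and put
$$F(u)=\Big(\sum_v|\psi_{u,v}|^2\Big)^{1/2},\qquad D=\sum_{a=1}^8\|W_a\psi-\psi\|^2 .$$
The triangle inequality gives $\|F\circ g_a-F\|\le\|W_a\psi-\psi\|$ for $a\le4$. For the set $Y$ of Lemma A.1,
$$\sum_{u\in Y}F(u)^2\le\|W_5\psi-\psi\|^2+\|W_6\psi-\psi\|^2.$$
That lemma therefore gives $\sum_{u\ne0}\sum_v|\psi_{u,v}|^2\le169D$.

Reversing the order of the coefficients conjugates $g_1^{\mathsf T},g_2^{\mathsf T},g_3^{\mathsf T},g_4^{\mathsf T}$ to $g_2,g_1,g_4,g_3$. The same argument, with $W_7,W_8$, bounds the mass of $\{v\ne0\}$ by $169D$. Hence
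$$\|\psi\|^2-|\psi_{0,0}|^2\le338D=1352\sum_{a=1}^8\Big\langle\psi,\frac{1-W_a}2\psi\Big\rangle.\qquad∎$$

*Proof of Theorem 1.1.* Apply Theorem 1.4 with $k=8$, $\gamma=1/1352$ and $\delta=1/100$.

Fold the ring into a chain whose site $i$, for $1\le i\le L$, consists of the ring sites $2i-1$, $2i$, $n+1-2i$ and $n+2-2i$. Every chain site has dimension $d=16(2K^2)^{32}$. Each $H_j$ is supported on two adjacent chain sites, and each such pair supports at most eight terms. So $H/320$ is a chain in the sense of Section 1.1, with gap at least $c/(L\log^2L)$.

The middle cut separates the two registers. Thus the reduced density matrix of $\Xi\otimes\Phi$ on the left half has norm at most $4^{-L}$. After adjusting a phase, $\|\Psi-\Xi\otimes\Phi\|\le\sqrt{2\delta}<0.15$. For any projection $P$ of rank at most $2^L$ on the left half, it follows that
$$\|P\Psi\|\le2^{-L/2}+0.15\le1/2 .$$
So the $2^L$ largest eigenvalues of the reduced density matrix of $\Psi$ sum to at most $1/4$. Each remaining eigenvalue is at most $2^{-L}$. The entropy is therefore at least $\frac34L\log2\ge L/2$.

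For small $\Delta$, take the largest power of two $L$ with $L\log^2L\le c/\Delta$. This gives the lower bound on $\mathsf S_d(\Delta)$, and the limit follows from (1.1). ∎

**Remark 4.2.** The bound on $\|P\Psi\|$ also shows that any unit vector whose overlap with $\Psi$ exceeds $1/2$ has Schmidt rank greater than $2^L$. Matrix product approximations of ground states with gap $\Delta$ can therefore require bond dimension $\exp\big(c\Delta^{-1}\log^{-2}(1/\Delta)\big)$, even at constant accuracy.

## Appendix A. An expansion lemma

The following is a finite version of the standard argument for relative property (T); see Burger (1991), Shalom (1999) and Kassabov (2007).

**Lemma A.1.** *Let $Y\subset X$ be the set of pairs $(p,q)$ in which $p$ or $q$ has degree $L-1$. For every $F:X\to\mathbb R$,*
$$\sum_{u\ne0}F(u)^2\le169\Big(\sum_{a=1}^4\|F\circ g_a-F\|^2+\sum_{u\in Y}F(u)^2\Big).$$

*Proof.* Neither side depends on $F(0)$, so we may assume $F(0)=0$ and $\|F\|=1$. Write the bracket as $\tau^2$ with $\tau\ge0$, and let $\mu=F^2$, a probability measure. Then $\mu(Y)\le\min(1,\tau^2)\le\tau$. By the Cauchy–Schwarz inequality, $|\mu(g_aE)-\mu(E)|\le2\tau$ for every $E\subset X$.

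Split $X\setminus\{0\}$ into $X_>$, $X_<$ and $X_=$, according to whether $\deg p$ is greater than, less than or equal to $\deg q$. Here $\deg0=-\infty$.

The map $g_1$ sends $(X_<\cup X_=)\setminus Y$ into $X_>$, and $g_2$ sends $(X_>\cup X_=)\setminus Y$ into $X_<$. Hence
$$\mu(X_<)+\mu(X_=)\le\mu(X_>)+3\tau,\qquad \mu(X_>)+\mu(X_=)\le\mu(X_<)+3\tau .$$
Adding these gives $\mu(X_=)\le3\tau$.

The maps $g_3$ and $g_4$ send $X_<$ and $X_>$, respectively, into $X_=$. So each of these two sets has measure at most $5\tau$. Therefore $1\le13\tau$. ∎

## References

- D. Aharonov, A. W. Harrow, Z. Landau, D. Nagaj, M. Szegedy and U. Vazirani (2014). Local tests of global entanglement and a counterexample to the generalized area law. *Proc. FOCS 2014*.
- A. Anshu, S. Balasubramanian, J. Haferkamp, A. W. Harrow and X. Tan. Depth-1 expanders on the unitary group and applications. Preprint (cited from memory).
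- I. Arad, A. Kitaev, Z. Landau and U. Vazirani (2013). An area law and sub-exponential algorithm for 1D systems. arXiv:1301.1162.
- N. P. Breuckmann and B. M. Terhal (2014). Space-time circuit-to-Hamiltonian construction and its applications. *J. Phys. A* 47.
- W. Bryc and Y. Wang (2023). Limit theorems for random Motzkin paths near boundary. arXiv preprint.
- M. Burger (1991). Kazhdan constants for $SL(3,\mathbb Z)$. *J. Reine Angew. Math.* 413.
- D. Gottesman and M. B. Hastings (2010). Entanglement versus gap for one-dimensional spin systems. *New J. Phys.* 12.
- M. B. Hastings (2007). An area law for one-dimensional quantum systems. *J. Stat. Mech.* P08024.
- J. B. Hough, M. Krishnapur, Y. Peres and B. Virág (2006). Determinantal processes and independence. *Probab. Surv.* 3.
- Y. Huang (2014). Area law in one dimension: degenerate ground states and Rényi entanglement entropy. arXiv:1403.0327.
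- S. Irani (2010). Ground state entanglement in one-dimensional translationally invariant quantum systems. *J. Math. Phys.* 51.
- M. Kassabov (2007). Universal lattices and unbounded rank expanders. *Invent. Math.* 170.
- W. Kohn (1964). Theory of the insulating state. *Phys. Rev.* 133.
- T. Kuwahara, Á. M. Alhambra and A. Anshu (2021). Improved thermal area law and quasilinear time algorithm for quantum Gibbs states. *Phys. Rev. X* 11.
- E. Lieb, T. Schultz and D. Mattis (1961). Two soluble models of an antiferromagnetic chain. *Ann. Phys.* 16.
- R. Movassagh and P. W. Shor (2016). Supercritical entanglement in local systems: counterexample to the area law for quantum matter. *Proc. Natl. Acad. Sci. USA* 113.
- D. Nagaj and P. Wocjan (2008). Hamiltonian quantum cellular automata in one dimension. *Phys. Rev. A* 78.
- Y. Shalom (1999). Bounded generation and Kazhdan's property (T). *Publ. Math. IHÉS* 90.
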